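\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\epsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Cubic moments, triple products, and estimates at small scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a closed surface whose curvature does not vanish, we show that the cube of a normalized Laplace eigenfunction of frequency $\lambda$ tends weakly to zero at the rate $\lambda^{-1/6}$. This settles the third moment case of the random wave conjecture on every closed negatively curved surface. The exponent is attained on the sphere, while in negative curvature we gain a power of $\log\lambda$ for almost all eigenfunctions. We also obtain a subconvex bound for the triple product $L$-function of three Maass forms which vary simultaneously, away from conductor dropping. The proofs rest on a trilinear oscillatory estimate, obtained by localizing to a shrinking scale and rescaling.
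\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth closed connected Riemannian surface with Gauss curvature $K$, and let $v_g$ be its area measure, scaled to have total mass one. We call $\psi$ an eigenfunction of frequency $\lambda\geq0$ if
$$-\Delta_g\psi=\lambda^2\psi,\qquad \|\psi\|_{L^2(M)}=1.$$
When $K<0$, Berry's random wave model \cite{Be77} predicts that real eigenfunctions of high frequency have Gaussian values. In terms of moments (see \cite{HeRa92,Hum18} in the hyperbolic case), the conjecture says that, for every $u\in C^\infty(M)$,
\begin{equation}\label{e:moments}
\int_M u\,\psi^n\,dv_g\longrightarrow \frac{1}{\sqrt{2\pi}}\int_\R t^ne^{-t^2/2}dt\int_M u\,dv_g\qquad\text{as }\lambda\to\infty .
\end{equation}
The case $n=1$ is an integration by parts, and the case $n=2$ is quantum unique ergodicity on $M$. To our knowledge, no case with $n\geq3$ has been proved on a non-arithmetic surface. In this article we prove the case $n=3$ on all negatively curved surfaces, for the entire sequence of eigenfunctions.

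Our treatment of a trilinear form resembles a scheme that Hezari and Rivi\`ere \cite{HR16} applied to $L^p$ norms and nodal sets. One cuts the problem into pieces at a shrinking scale $\tau$, dilates each piece so that the large parameter becomes $\lambda\tau$, and applies a universal estimate there. The resulting bound improves whenever the $L^2$ mass is known not to concentrate at small scales. We use this last principle, with their small scale quantum ergodicity theorem, for the logarithmic gain in Theorem \ref{t:log}.

\subsection{Cubic moments}

The three eigenfunctions need not be equal. We only ask that their frequencies be the sides of a nondegenerate triangle.

\begin{theo}\label{t:main}
Let $\delta>0$, let $u\in C^\infty(M)$, and suppose that $K$ does not vanish on $\supp u$. There is $C>0$ with the following property. If $\psi_1,\psi_2,\psi_3$ are eigenfunctions whose frequencies satisfy
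\begin{equation}\label{e:triangle}
\lambda:=\lambda_1+\lambda_2+\lambda_3\geq1,\qquad \max_j\lambda_j\leq\Big(\frac12-\delta\Big)\lambda,
\end{equation}
then
$$\Big|\int_M u\,\psi_1\psi_2\psi_3\,dv_g\Big|\leq C\lambda^{-1/6}.$$
In particular, \eqref{e:moments} holds with $n=3$ on every closed surface of negative curvature.
\end{theo}

The exponent $1/6$ is optimal: Appendix \ref{a:sphere} gives real spherical harmonics with $|\int\psi^3|\geq c\lambda^{-1/6}$. The curvature hypothesis cannot be dropped either. If $e_1,e_2,e_3$ are unit vectors of $\R^2$ with sum zero, the functions $\sum_k\cos(m\,e_k\cdot x)$, $m\geq1$, solve the eigenvalue equation on a flat hexagonal torus. Their squares and their cubes all have mean $3/2$.

In negative curvature, the small scale quantum ergodicity theorem of \cite{HR16} lets us go below the bound which is sharp on the sphere.

\begin{theo}\label{t:log}
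Suppose that $K<0$ on $M$. Let $(\psi_j)$ be an orthonormal basis of eigenfunctions with nondecreasing frequencies $\lambda_j$, and let $0<\beta<1/12$. There is a set $S\subset\mathbb N$ of density one such that, for every $u\in C^\infty(M)$,
$$\int_M u\,\psi_j^3\,dv_g=O\big(\lambda_j^{-1/6}(\log\lambda_j)^{-\beta}\big),\qquad j\in S .$$
\end{theo}

\textbf{Background on cubic moments}. The earlier cases of \eqref{e:moments} with $n=3$ that we know of concern Hecke--Maass forms and go through $L$-functions. On the modular surface, Watson \cite{Wa02} treated $u=1$, where his formula and known bounds for $L$-functions give $O(\lambda^{-1/6+\nu})$ for every $\nu>0$. Huang \cite{Hu24} obtained $O(\lambda^{-1/12+\nu})$ for smooth compactly supported $u$. The proof of Theorem \ref{t:main} uses the eigenvalue equation only in a fixed neighborhood of $\supp u$. It therefore gives $O(\lambda^{-1/6})$ in Huang's setting, without Hecke operators.

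On a general surface, transversal bilinear estimates as in \cite{BGT05} lead to the bound $O(1)$, which the torus saturates. Asymptotics for spectral sums of squares of triple products, in terms of the triangle formed by the frequencies, are due to Wyman \cite{Wy22}. See \cite{WXZ26} for more factors.

\begin{rema}
Jakobson and Nadirashvili \cite{JN02} proved that the positive and negative parts of a nonconstant real eigenfunction have comparable $L^p$ norms, which left open whether the ratio tends to one. If $K$ never vanishes, Theorem \ref{t:main} and the inequality $\|\psi\|_{L^3}\geq1$ give $\|\psi_+\|_{L^3}/\|\psi_-\|_{L^3}=1+O(\lambda^{-1/6})$.
\end{rema}

\subsection{Triple product $L$-functions}

Our second application is to the subconvexity problem.

\begin{theo}\label{t:L}
Let $\delta,\nu>0$. Let $\psi_1,\psi_2,\psi_3$ be Hecke--Maass cusp forms for $SL_2(\Z)$, with eigenvalues $\frac14+t_j^2$, $t_j>0$, and put $T=t_1+t_2+t_3$. Suppose that $|t_1\pm t_2\pm t_3|\geq\delta T$ for all choices of signs. Then
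$$L\big(\tfrac12,\psi_1\times\psi_2\times\psi_3\big)\leq C_{\delta,\nu}\,T^{5/3+\nu},$$
where $C_{\delta,\nu}$ depends on none of the three forms.
\end{theo}

The analytic conductor $\mathcal Q$ has size $T^8$ here. The convexity exponent is $1/4$, and our bound is $\mathcal Q^{1/4-1/24+\nu}$. No triangle inequality is required of the $t_j$.

\textbf{Background on subconvexity}. With two of the forms fixed, Bernstein and Reznikov \cite{BR10} proved the bound $T^{5/3+\nu}$ on compact quotients, and Blomer, Jana and Nelson \cite{BJN23} reached $T^{4/3+\nu}$. The latter is stronger than Theorem \ref{t:L} in that special case. Joint variation in the level aspect was studied by Hu, Michel and Nelson \cite{HMN22}, following \cite{MV10}. Nelson \cite{Ne23} proved subconvexity away from conductor dropping for $U_{n+1}\times U_n$. We know of no earlier subconvex bound for triple products of three general Maass forms with comparable large parameters. Our hypothesis excludes conductor dropping, and in particular the range relevant to quantum unique ergodicity.

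\subsection{Outline of the proof}

Both problems reduce to a form $\int e^{i\lambda\phi(x,y,z)}a\,f_1(x)f_2(y)f_3(z)$, for which freezing one variable gives the bound $\lambda^{-1/2}$. We improve this to $\lambda^{-2/3}$ when a plane field attached to $\phi$ is a contact structure.

After the Cauchy--Schwarz inequality in $z$, we sort the pairs $(x,x')$ by their distance $\tau$. The pairs with $\tau\leq\eps$ gain a factor $\eps$. For larger $\tau$ we dilate by $1/\tau$, and the contact condition makes the dilated operator nondegenerate, with large parameter $\lambda\tau$. The two bounds balance at $\eps=\lambda^{-1/3}$. The second bound involves the mass of $f_1$ and $f_2$ on short intervals. This is where quantum ergodicity enters Theorem \ref{t:log}; the other two theorems use no ergodic theory.

On a surface, $\phi$ is the least weighted length of a tripod joining three points, and the contact condition is $K\neq0$. For $L$-functions, $\phi$ is explicit, and the conditions on it say that the conductor does not drop.

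\begin{rema}
For phases $S(x,y)+z(x+y)$, the bound $\lambda^{-2/3}$ corresponds, by a Fourier transform, to an estimate of Li \cite{Li13}; see also Xiao \cite{Xi17}. The use of Cauchy--Schwarz followed by a splitting near the diagonal comes from those works. For general analytic phases which are not rank one degenerate, Christ \cite{Ch20} obtained an unspecified exponent larger than $1/2$.
\end{rema}

Section \ref{s:osc} contains the trilinear estimate. The three theorems are deduced from it in Section \ref{s:proof}, and Appendix \ref{a:sphere} treats the sphere.

\section{A trilinear estimate at small scales}\label{s:osc}

We fix an even function $\chi\in C_c^\infty((-2,2))$ with values in $[0,1]$ and equal to $1$ on $[-1,1]$. Given a smooth real phase $\phi$ on an open subset of $\R^3$, and a smooth amplitude $a$ compactly supported there, we set
$$\Lambda(f_1,f_2,f_3)=\int_{\R^3}e^{i\lambda\phi(x,y,z)}a(x,y,z)f_1(x)f_2(y)f_3(z)\,dx\,dy\,dz .$$
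Write $p=\phi_{yz}$, $q=\phi_{xz}$, $r=\phi_{xy}$ and
\begin{equation}\label{e:D}
\cD=p^2(rq_x-qr_x)+q^2(pr_y-rp_y)+r^2(qp_z-pq_z).
\end{equation}
We say that $\phi$ is \emph{twisted} at a point if $pqr\cD\neq0$ there. We measure concentration at scale $\eta$ by
$$m_\eta(f)=\sup\big\{\|f\|_{L^2(J)}:\ J\text{ an interval of length }\eta\big\}.$$

\begin{prop}\label{p:osc}
Suppose that $\phi$ is twisted on $\supp a$. There is $C>0$ such that, if $\lambda\geq1$, $\lambda^{-1/2}\leq\eps\leq\eta\leq1$ and $\|f_j\|_{L^2}\leq1$ for $j=1,2,3$, then
\begin{equation}\label{e:osc}
|\Lambda(f_1,f_2,f_3)|^2\leq\frac C\lambda\left(\eps+\frac{m_\eta(f_1)m_\eta(f_2)}{(\lambda\eps)^{1/2}}+\frac1{(\lambda\eta)^{1/2}}\right).
\end{equation}
In particular, taking $\eta=1$ and $\eps=\lambda^{-1/3}$, we have for arbitrary $f_j\in L^2(\R)$
\begin{equation}\label{e:23}
|\Lambda(f_1,f_2,f_3)|\leq C\lambda^{-2/3}\|f_1\|_{L^2}\|f_2\|_{L^2}\|f_3\|_{L^2}.
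\end{equation}
\end{prop}

All constants in this section are uniform in families, as the proofs show. Precisely, they stay bounded if the supports stay in a bounded set, the phases and amplitudes are bounded in $C^\infty$ on neighborhoods of fixed size of the supports, and the quantities assumed to be nonzero stay away from zero.

\subsection{The contact condition}

Assume that $pqr\neq0$, and consider the vector fields
$$V_1=q\partial_y-r\partial_z,\qquad V_2=r\partial_z-p\partial_x.$$
Up to a factor, $V_1$ is the only vector field that annihilates $x$ and $\phi_x$, and $V_2$ is the only one that annihilates $y$ and $\phi_y$.

\begin{lemm}\label{l:contact}
At a point where $pqr\neq0$, one has $\cD\neq0$ if and only if $V_1$, $V_2$ and $[V_1,V_2]$ are linearly independent.
\end{lemm}

\begin{proof}
The fields $V_1,V_2$ span the kernel of $\omega=dx/p+dy/q+dz/r$. Hence the independence is equivalent to $\omega\wedge d\omega\neq0$. The coefficient of $dx\wedge dy\wedge dz$ in this form is
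$$\frac1p\Big(\frac{q_z}{q^2}-\frac{r_y}{r^2}\Big)+\frac1q\Big(\frac{r_x}{r^2}-\frac{p_z}{p^2}\Big)+\frac1r\Big(\frac{p_y}{p^2}-\frac{q_x}{q^2}\Big)=-\frac{\cD}{(pqr)^2}.\qedhere$$
\end{proof}

\subsection{The universal $L^2$ estimate}

We need H\"ormander's estimate \cite{Ho73} and its classical variant with a phase variable. We include the proof because its uniformity matters to us.

\begin{lemm}\label{l:L2}
Let $X,Y\in\R^n$ and $z\in\R^N$, where $N\in\{0,1\}$. Let $\Psi(X,Y,z)$ be smooth and real, and let $b\in C_c^\infty$. Put
$$E=\det\begin{pmatrix}\Psi_{XY}&\Psi_{Xz}\\ \Psi_{zY}&\Psi_{zz}\end{pmatrix},$$
and suppose that $|\Psi_z|+|E|\geq c_0>0$ on $\supp b$. Then, for $k\geq1$, the operator $U$ with kernel $\int e^{ik\Psi}b\,dz$ has norm at most $Ck^{-(n+N)/2}$ on $L^2(\R^n)$. When $N=0$, the variable $z$ is omitted throughout.
\end{lemm}

\begin{proof}
By a partition of unity we may assume that $b$ is supported in a small cube, on which either $|\Psi_z|\geq c_0/4$ or $|E|\geq c_0/4$. In the first case the kernel is $O(k^{-\infty})$.

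In the second case, if the cube is small enough, the map $(X,z)\mapsto\nabla_{Y,z}\Psi$ is uniformly bi-Lipschitz for each $Y$. The kernel of $UU^*$ is
$$\int_{\R^N}\left(\iint e^{ik(\Psi(X,Y,z)-\Psi(X',Y,z+t))}\,b(X,Y,z)\overline{b(X',Y,z+t)}\,dY\,dz\right)dt .$$
Let $\varrho=|X-X'|+|t|$. As a function of $(Y,z)$, the phase difference has gradient at least $c\varrho$, and all its derivatives are $O(\varrho)$. The inner integral is therefore $O((1+k\varrho)^{-n-N-1})$. Schur's test gives $\|UU^*\|\leq Ck^{-n-N}$.
\end{proof}

\subsection{Proof of Proposition \ref{p:osc}}

We may assume that $a$ is supported in a cube of side $\delta_0$ on which $\phi$ is twisted. The number $\delta_0$ will be chosen small, independently of $\lambda$. Put
$$G_x(z)=\int e^{i\lambda\phi(x,y,z)}a(x,y,z)f_2(y)\,dy,\qquad G=\int f_1(x)G_x\,dx .$$
Then $|\Lambda|\leq\|G\|_{L^2}$, and
\begin{equation}\label{e:square}
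\|G\|_{L^2}^2=\iint f_1(x')\overline{f_1(x)}\,\la G_{x'},G_x\ra\,dx\,dx'.
\end{equation}
Let $\chi_1(\xi)=\chi(\xi)-\chi(2\xi)$, which is supported in $\frac12\leq|\xi|\leq2$. We insert in \eqref{e:square} the partition
$$1=\chi\Big(\frac{x'-x}\eps\Big)+\sum_{\tau\in\{2\eps,4\eps,\dots\}}\chi_1\Big(\frac{x'-x}\tau\Big),$$
and call the resulting terms $I_0$ and $I_\tau$. Only the scales $\tau\leq2\delta_0$ contribute.

\subsubsection{Distances below $\eps$}
Since $p\neq0$, Lemma \ref{l:L2} with $n=1$ and $N=0$ gives $\|G_x\|_{L^2}\leq C\lambda^{-1/2}$. Thus
\begin{equation}\label{e:near}
|I_0|\leq\frac C\lambda\iint_{|x-x'|\leq2\eps}|f_1(x)||f_1(x')|\,dx\,dx'\leq\frac{C\eps}\lambda .
\end{equation}

\subsubsection{Rescaling}
Written out, $I_\tau$ is an integral over $(x,x',y,y',z)$ with phase $\phi(x',y',z)-\phi(x,y,z)$. The $z$-derivative of this phase is $\tilde q\,(x'-x)+\tilde p\,(y'-y)$, where $\tilde p,\tilde q$ are averages of $p,q$ over a segment in the cube. Choose $A\geq1$ large in terms of the bounds on $q$ and $1/p$. Where $|y'-y|\geq A\tau$, this derivative has size at least $c|y'-y|$, and the higher $z$-derivatives are $O(|y'-y|)$. Integrating by parts in $z$, we may therefore insert the factor $\chi((y'-y)/A\tau)$ at the cost of $O((\lambda\tau)^{-4})$.

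Now set $x'=x+\tau\xi$, $y'=y+\tau\zeta$ and $k=\lambda\tau$. We obtain
\begin{equation}\label{e:rescaled}
I_\tau=\tau^2\int e^{ik\Psi_\tau}\,b_\tau\,F_1(x,\xi)F_2(y,\zeta)\,dx\,d\xi\,dy\,d\zeta\,dz+O(k^{-4}),
\end{equation}
where
\begin{align*}
\Psi_\tau&=\int_0^1(\xi\phi_x+\zeta\phi_y)(x+t\tau\xi,\,y+t\tau\zeta,\,z)\,dt,\\
b_\tau&=a(x+\tau\xi,y+\tau\zeta,z)\,\overline{a(x,y,z)}\,\chi_1(\xi)\chi(\zeta/A),\\
F_j(x,\xi)&=f_j(x+\tau\xi)\,\overline{f_j(x)}\,\mathbf 1_{|\xi|\leq2A}.
\end{align*}
Both $\Psi_\tau$ and $b_\tau$ are smooth in all variables, down to $\tau=0$. Integrating first in $\xi$, we also see that
\begin{equation}\label{e:F}
\|F_j\|_{L^2(\R^2)}\leq C\tau^{-1/2}m_\tau(f_j).
\end{equation}

\subsubsection{The rescaled phase is nondegenerate}
We check the hypothesis of Lemma \ref{l:L2} with $X=(x,\xi)$ and $Y=(y,\zeta)$. At $\tau=0$ we have $\Psi_0=D\phi$, where $D=\xi\partial_x+\zeta\partial_y$. Hence $\partial_z\Psi_0=\xi q+\zeta p$, and
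$$E=\det\begin{pmatrix}Dr&r&Dq\\ r&0&q\\ Dp&p&\xi q_z+\zeta p_z\end{pmatrix}
=qr\,Dp+pr\,Dq-pq\,Dr-r^2(\xi q_z+\zeta p_z).$$
Where $\partial_z\Psi_0=0$, we have $(\xi,\zeta)=(\xi/p)(p,-q)$. Substituting this and using $p_x=q_y$, we find
$$E=\frac\xi p\,\cD .$$
This is nonzero because $|\xi|\geq1/2$. By compactness, $|\partial_z\Psi_0|+|E|$ has a positive lower bound for $(x,y,z)\in\supp a$, $\frac12\leq|\xi|\leq2$ and $|\zeta|\leq2A$. The bound does not depend on $\delta_0$. If $\delta_0$ is small enough, half of it holds for $\Psi_\tau$ whenever $\tau\leq2\delta_0$.

\subsubsection{Conclusion}
Lemma \ref{l:L2} with $n=2$ and $N=1$, together with \eqref{e:rescaled} and \eqref{e:F}, gives
$$|I_\tau|\leq C\lambda^{-3/2}\tau^{-1/2}m_\tau(f_1)m_\tau(f_2)+C(\lambda\tau)^{-4}.$$
We use $m_\tau\leq m_\eta$ for $\tau\leq\eta$ and $m_\tau\leq1$ for $\tau>\eta$, and sum the geometric series. Since $\eps\geq\lambda^{-1/2}$, the error terms add up to $O(\lambda^{-2})=O(\eps/\lambda)$. With \eqref{e:near}, this proves \eqref{e:osc}.\qed

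\section{Proof of the main results}\label{s:proof}

For an eigenfunction $\psi$ and $0<\eta\leq1$, set
$$\cM_\eta(\psi)=\eta^{-1/2}\sup_{y\in M}\|\psi\|_{L^2(B(y,\eta))}.$$
This quantity also governs Sogge's localized form \cite{So16} of the $L^p$ estimates of \cite{HR16}. Theorems \ref{t:main} and \ref{t:log} will both follow from the next statement.

\begin{prop}\label{p:local}
Under the hypotheses of Theorem \ref{t:main}, for $\lambda^{-1/2}\leq\eps\leq\eta\leq1$,
$$\Big|\int_Mu\,\psi_1\psi_2\psi_3\,dv_g\Big|^2\leq C\left(\eps+\frac{\cM_\eta(\psi_1)\cM_\eta(\psi_2)}{(\lambda\eps)^{1/2}}+\frac1{(\lambda\eta)^{1/2}}\right).$$
\end{prop}

We prove it in paragraphs \ref{ss:balls}--\ref{ss:prooflocal}. We may assume that the frequencies are large.

\subsection{From small balls to short arcs}\label{ss:balls}

We use the standard reproducing formula for eigenfunctions (see \cite[Lemma 5.1.3]{So93} and \cite{BGT05}). There are $0<4s_-<s_+<1$, with $s_+$ as small as we wish, such that every eigenfunction of frequency $\lambda\geq1$ satisfies
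\begin{equation}\label{e:reproduce}
\psi(x)=\lambda^{1/2}\int_Me^{i\lambda d(x,y)}b_\lambda(x,y)\psi(y)\,dy+O(\lambda^{-\infty})\|\psi\|_{L^2(B(x,1))}.
\end{equation}
Here $d$ is the distance and $dy$ is the Riemannian area. The amplitude $b_\lambda$ is bounded in $C^\infty$ and vanishes unless $2s_-\leq d(x,y)\leq s_+/2$. In particular $\|\psi\|_{L^\infty}\leq C\lambda^{1/2}$.

One obtains \eqref{e:reproduce} by integrating the Hadamard parametrix of $\cos(t\sqrt{-\Delta_g})$ against $e^{i\lambda t}$ over a short interval of positive times. By finite speed of propagation, the constants depend only on the local geometry. The formula therefore holds uniformly for the dilated metrics $\eta^{-2}g$, $0<\eta\leq1$. We take $2s_+$ below the injectivity radius, and so small that geodesic circles of radius at most $2s_+$ have positive geodesic curvature.

Fix $x_0\in\supp u$. Let $e(\theta)\in T_{x_0}M$ be the unit vector of angle $\theta$, and put
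$$\sigma(s,\theta)=\exp_{x_0}(s\,e(\theta)),\qquad s_-\leq s\leq s_+ .$$
Let $v_0>0$ be the minimum of $|\partial_\theta\sigma|$. Let $P_\lambda$ be the operator on $\R/2\pi\Z$ which multiplies $e^{in\theta}$ by $\chi(8n/v_0\lambda)$. To an eigenfunction $\psi$ of frequency $\lambda$ we attach the functions
$$f^s=P_\lambda\big(\psi\circ\sigma(s,\cdot)\big).$$

\begin{lemm}\label{l:arcs}
For $\lambda^{-2/3}\leq\eta\leq1$ and $s_-\leq s\leq s_+$, one has $m_\eta(f^s)\leq C\cM_\eta(\psi)$. In particular $\|f^s\|_{L^2}\leq C$.
\end{lemm}

\begin{proof}
Fix $\theta_0$, put $y_0=\sigma(s,\theta_0)$, and write $\theta=\theta_0+\eta t$. For the metric $\eta^{-2}g$, the function $\psi$ has frequency $k=\lambda\eta\geq\lambda^{1/3}$. Its $L^2$ norm on the unit ball centered at $y_0$ is at most $C\eta^{-1/2}\cM_\eta(\psi)$. The curve $\gamma(t)=\sigma(s,\theta_0+\eta t)$ is bounded in $C^\infty$ in normal coordinates, and has speed $v\geq v_0$ at $t=0$.

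We apply \eqref{e:reproduce} for this metric, in polar coordinates $(s',\omega)$ around $y_0$, with $\omega$ measured from $\gamma'(0)$. For $|t|\leq2t_0$, where $t_0$ is a small constant, we get
$$\psi(\gamma(t))=k^{1/2}\int_{s_-}^{s_+}\!\!\int e^{ik\varphi(t,\omega,s')}b(t,\omega,s')\psi(s',\omega)\,d\omega\,ds'+O(\lambda^{-\infty}),$$
with $\varphi_t(0,\omega,s')=-v\cos\omega$. Split the integral as $h_1+h_2$, according to whether $|\cos\omega|\leq3/4$ or not. If $t_0$ is small, then $|\varphi_{t\omega}|\geq v_0/2$ in the first region and $|\varphi_t|\geq v_0/2$ in the second.

Lemma \ref{l:L2}, applied for each $s'$, bounds the norm of $\chi(t/t_0)h_1$ in $L^2(dt)$ by $C\eta^{-1/2}\cM_\eta(\psi)$. Its norm in $L^2(d\theta)$ is thus at most $C\cM_\eta(\psi)$, and $P_\lambda$ is a contraction.

The $n$-th Fourier coefficient in $\theta$ of $\chi(t/t_0)h_2$ involves the phase $k(\varphi-nt/\lambda)$. This is nonstationary in $t$ when $|n|\leq v_0\lambda/4$. Hence $P_\lambda(\chi(t/t_0)h_2)=O(\lambda^{-\infty})$.

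Finally, the kernel of $P_\lambda$ decays rapidly at scale $1/\lambda$. So the remaining part $(1-\chi(t/t_0))\,\psi\circ\sigma$ contributes $O(\lambda^{-\infty})$ to $f^s$ on $|t|\leq t_0/2$. All these errors can be absorbed, since covering $M$ by $O(\eta^{-2})$ balls shows that $\cM_\eta(\psi)\geq c\eta^{1/2}$. We have proved the bound on arcs of length $t_0\eta$, and the lemma follows.
\end{proof}

\subsection{The phase and the curvature}

Let $c=(c_1,c_2,c_3)$ satisfy $\sum c_j=1$ and $c_j\leq\frac12-\delta$, so that $c_j\geq2\delta$. For $s\in[s_-,s_+]^3$, $\theta\in(\R/2\pi\Z)^3$ and $x$ near $x_0$, define
$$\Phi(x,\theta)=\sum_{j=1}^3c_j\,d\big(x,\sigma(s_j,\theta_j)\big).$$
Write $e_j=e(\theta_j)$ and $n_j=e(\theta_j+\pi/2)$. Then $\nabla_x\Phi(x_0,\theta)=-\sum c_je_j$. Let $Z$ be the compact set of parameters $(c,s,\theta)$ at which this vector vanishes.

On $Z$, the strict triangle inequalities force the $e_j$ to be pairwise independent. The Hessian of $\Phi$ in $x$ at $x_0$ is
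$$H=\sum_jc_j\kappa_j\,n_j\otimes n_j,$$
where $\kappa_j>0$ is the geodesic curvature at $x_0$ of the circle centered at $\sigma(s_j,\theta_j)$. Thus $H$ is positive definite. For parameters near $Z$, it follows that $\Phi(\cdot,\theta)$ has a unique critical point $x(\theta)$ in a fixed small ball around $x_0$. It is nondegenerate and depends smoothly on $(c,s,\theta)$. We set
$$\phi(\theta)=\Phi(x(\theta),\theta).$$

\begin{lemm}\label{l:twisted}
If $K(x_0)\neq0$, then $\phi$ is twisted at every point of $Z$.
\end{lemm}

\begin{proof}
We have $\partial_{\theta_j}\nabla_x\Phi(x_0,\theta)=-c_jn_j$, and $\Phi_{\theta_i\theta_j}=0$ for $i\neq j$. Moreover, in dimension two, $H^{-1}=(\det H)^{-1}\sum c_j\kappa_j\,e_j\otimes e_j$. Therefore, on $Z$,
$$\phi_{\theta_1\theta_2}=-c_1c_2\la H^{-1}n_1,n_2\ra=-\frac{c_1c_2c_3\kappa_3}{\det H}\la e_3,n_1\ra\la e_3,n_2\ra\neq0 .$$
The same holds for the other two mixed derivatives.

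Now fix $(c,s)$, and let $\theta$ vary near a point of $Z$. Let $w_j(\theta)$ be the unit vector at $x(\theta)$ pointing to $\sigma(s_j,\theta_j)$. The critical point equation $\sum c_jw_j=0$ determines the products $\la w_i,w_j\ra$. Hence $w_j=R_{\alpha_j}w_1$, where $R_\alpha$ is the rotation of angle $\alpha$ and the $\alpha_j$ are constants, with $\alpha_1=0$ and $\sin\alpha_2\neq0$.

The map $\theta\mapsto(x(\theta),w_1(\theta))$ into the unit tangent bundle $SM$ has a smooth left inverse. Indeed, one recovers $\theta_j$ from $(x,w)$ by following the geodesic with initial vector $R_{\alpha_j}w$ until it crosses the circle $\sigma(s_j,\cdot)$, and this crossing is transversal. Both spaces have dimension three, so the map is a local diffeomorphism. We use it to identify them.

Let $Y_\alpha$ be the vector field on $SM$ whose flow moves $x$ along the geodesic with initial vector $R_\alpha w$, and moves $w$ by parallel transport. Under the flow of $Y_{\alpha_j}$, the point $x$ slides along the $j$-th geodesic, which itself does not change. This flow thus preserves $\theta_j$. It also preserves $\phi_{\theta_j}=\Phi_{\theta_j}(x(\theta),\theta)$. Indeed, by the first variation formula, this is $c_j$ times the scalar product of $\partial_\theta\sigma$ with the unit tangent of that geodesic at its endpoint. It follows that $Y_0$ and $Y_{\alpha_2}$ are nonzero multiples of the fields $V_1$ and $V_2$ of Lemma \ref{l:contact}.

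We have $Y_\alpha=\cos\alpha\,Y_0+\sin\alpha\,Y_{\pi/2}$. By the structure equations of a surface, $[Y_0,Y_{\pi/2}]$ is, up to sign, $K$ times the generator of the rotations of the fibers. So $Y_0$, $Y_{\alpha_2}$ and their bracket are independent exactly where $K\neq0$. Lemma \ref{l:contact} completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{p:local}}\label{ss:prooflocal}

By a partition of unity, we may assume that $u$ is supported in $B(x_0,\delta_1)$, where $K(x_0)\neq0$ and $\delta_1$ is small in terms of $x_0$ and $\delta$. Put $c_j=\lambda_j/\lambda$, and let $f_j^s$ be the functions attached to $\psi_j$.

As in \cite{BGT05}, we write \eqref{e:reproduce} in the polar coordinates $y=\sigma(s,\theta)$. The derivative $\partial_\theta d(x,\sigma(s,\theta))$ vanishes at $x=x_0$, so its modulus is at most $v_0/16$ on $\supp u$ if $\delta_1$ is small. The Fourier coefficients in $\theta$ of the kernel are then $O(|n|^{-\infty})$ for $|n|\geq v_0\lambda_j/8$. We may therefore insert $P_{\lambda_j}$, and obtain on $\supp u$
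$$\psi_j(x)=\lambda^{1/2}\int_{s_-}^{s_+}\!\!\int e^{i\lambda c_jd(x,\sigma(s,\theta))}\,b_j(x,s,\theta)f_j^s(\theta)\,d\theta\,ds+O(\lambda^{-\infty}),$$
with $b_j$ bounded in $C^\infty$. Multiplying the three formulas gives
$$\int_Mu\,\psi_1\psi_2\psi_3\,dv_g=\lambda^{3/2}\iint\Big(\int e^{i\lambda\Phi(x,\theta)}B(x,s,\theta)\,dx\Big)\prod_{j}f_j^{s_j}(\theta_j)\,d\theta\,ds+O(\lambda^{-\infty}),$$
where $B$ is bounded in $C^\infty$ and vanishes for $x\notin\supp u$.

By Lemma \ref{l:twisted} and compactness, there is $\delta_2>0$, independent of $\delta_1$, such that $\phi$ is defined and uniformly twisted on $\{|\sum c_je_j|\leq3\delta_2\}$. If $\delta_1$ is small enough, then $|\nabla_x\Phi|\geq\delta_2/2$ on $\supp u$ whenever $|\sum c_je_j|\geq\delta_2$. We can thus insert the cutoff $\chi(|\sum c_je_j|/\delta_2)$ with a negligible error.

By stationary phase with parameters, the $x$-integral then equals $\lambda^{-1}e^{i\lambda\phi(\theta)}a(\theta)$. The amplitude $a$ is supported where the cutoff is, and is bounded in $C^\infty$ uniformly in $(c,s,\lambda)$. If $\Lambda_{c,s}$ denotes the trilinear form with this phase and amplitude, we have shown that
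$$\Big|\int_Mu\,\psi_1\psi_2\psi_3\,dv_g\Big|\leq C\lambda^{1/2}\sup_s\big|\Lambda_{c,s}(f_1^{s_1},f_2^{s_2},f_3^{s_3})\big|+O(\lambda^{-\infty}).$$
Proposition \ref{p:osc}, applied in local charts of the torus, and Lemma \ref{l:arcs} now give the result.\qed

\subsection{Proof of Theorems \ref{t:main} and \ref{t:log}}

Since $\cM_1(\psi)\leq1$, Theorem \ref{t:main} is the case $\eta=1$, $\eps=\lambda^{-1/3}$ of Proposition \ref{p:local}.

For Theorem \ref{t:log} we use \cite[Lemma 3.1]{HR16}; a result of the same kind was proved independently by Han \cite{Han15}. On a negatively curved surface it gives the following. For $0<\kappa<1/4$ and any orthonormal basis of eigenfunctions, there is a set $S$ of density one such that
\begin{equation}\label{e:HR}
\sup_{y\in M}\int_{B(y,\eta_j)}|\psi_j|^2dv_g\leq C\eta_j^2,\qquad\eta_j=(\log\lambda_j)^{-\kappa},\quad j\in S .
\end{equation}
The lemma is stated there in spectral windows and for the enlarged balls of a covering. Every $B(y,\eta_j)$ lies in one of those balls, so \eqref{e:HR} follows by taking the union over consecutive windows.

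Choose $\kappa=3\beta$. By \eqref{e:HR}, $\cM_{\eta_j}(\psi_j)^2\leq C\eta_j$. We apply Proposition \ref{p:local} with $\lambda=3\lambda_j$, $\eta=\eta_j$ and $\eps=\lambda^{-1/3}\eta_j^{2/3}$. For large $j\in S$ it gives
$$\Big|\int_Mu\,\psi_j^3\,dv_g\Big|^2\leq C\lambda_j^{-1/3}\eta_j^{2/3}+C(\lambda_j\eta_j)^{-1/2}\leq C\lambda_j^{-1/3}(\log\lambda_j)^{-2\beta}.\qed$$

\subsection{Proof of Theorem \ref{t:L}}

We test Ichino's formula on a truncation of the invariant trilinear kernel used in \cite{BR10}. The resulting integral is close in spirit to the pairings of automorphic distributions of Miller and Schmid \cite{MS08}. Below, $\nu>0$ is arbitrarily small and may change from line to line.

\subsubsection{Automorphic preliminaries}
Let $G=PGL_2(\R)$ and $\Gamma=PGL_2(\Z)$. Let $\psi$ be a Hecke--Maass cusp form with spectral parameter $t$ and Hecke eigenvalues $\lambda_\psi(m)$. Recall that $t$ is real and larger than $1$.

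The form $\psi$ generates a unitary principal series representation $(\pi,\mathcal V)$ of $G$, with an isometric equivariant embedding $\iota$ into $L^2(\Gamma\backslash G)$. We realize $\mathcal V$ as the space of smooth even functions on $\R^2\setminus\{0\}$ which are homogeneous of degree $-1+2it$. A matrix $h$ of determinant $1$ acts by $v\mapsto v\circ h^{-1}$. A matrix of determinant $-1$ acts in the same way, up to a sign given by the parity of $\psi$. Restriction to the unit circle identifies $\mathcal V$ with $C^\infty(\T)$, where $\T=\R/\pi\Z$. The invariant norm is that of $L^2(\T)$ for the probability measure. We put $\psi^{(n)}=\iota(e^{2in\theta})$.

We use three published results. The first is the Fourier--Whittaker expansion \cite[Section 2]{BH08}. With $g_{x,y}=\left(\begin{smallmatrix}y&x\\0&1\end{smallmatrix}\right)$, for every $v\in\mathcal V$,
\begin{equation}\label{e:whittaker}
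\iota(v)(g_{x,y})=\sum_{m\neq0}\frac{\lambda_\psi(|m|)}{|m|^{1/2}}W_v(my)e^{2\pi imx},\qquad
\int_{\R}|W_v(y)|^2\frac{dy}{|y|}=\frac{C_1\|v\|^2}{L(1,\sym^2\psi)},
\end{equation}
where $C_1$ is absolute.

The second consists of the bounds of Iwaniec \cite{Iw92} and of Hoffstein and Lockhart \cite{HL94}:
\begin{equation}\label{e:IHL}
\sum_{m\leq X}|\lambda_\psi(m)|^2\leq C_\nu t^\nu X\quad(X>0),\qquad C_\nu^{-1}t^{-\nu}\leq L(1,\sym^2\psi)\leq C_\nu t^\nu .
\end{equation}

The third is Ichino's formula \cite{Ic08}. Let $\Pi=\pi_1\otimes\pi_2\otimes\pi_3$ be the diagonal action of $G$ on $C^\infty(\T^3)$. For $w=\sum_{n\in\Z^3}\hat w(n)e^{2in\cdot\theta}$, define
$$\ell(w)=\int_{\Gamma\backslash G}\sum_{n\in\Z^3}\hat w(n)\,\psi_1^{(n_1)}(g)\psi_2^{(n_2)}(g)\psi_3^{(n_3)}(g)\,dg .$$
The forms are unramified at all finite places. The formula then says that, for trigonometric polynomials $w$,
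\begin{equation}\label{e:ichino}
|\ell(w)|^2=C_2\,\frac{L(\frac12,\psi_1\times\psi_2\times\psi_3)}{\prod_jL(1,\sym^2\psi_j)}\int_G\la\Pi(h)w,w\ra\,dh .
\end{equation}
Here $C_2>0$ is absolute, and the $L$-functions are taken without gamma factors.

\subsubsection{Size of the evaluation functionals}
The next proof follows an argument of Bernstein and Reznikov \cite{BR02}.

\begin{lemm}\label{l:eval}
For $N\geq t$ and $g\in G$,
$$S(g):=\sum_{n\in\Z}\frac{|\psi^{(n)}(g)|^2}{1+n^2/N^2}\leq C_\nu t^\nu N .$$
\end{lemm}

\begin{proof}
The number $S(g)$ is the squared norm of the functional $v\mapsto\iota(v)(g)$ for the Hermitian form $Q(v)=\|v\|^2+(2N)^{-2}\|v'\|^2$. Up to sign, $\pi(h)$ acts by a diffeomorphism of $\T$, followed by multiplication by $J_h^{-1+2it}$, where $J_h$ is smooth and positive. Since $N\geq t$, we have $Q(\pi(h)v)\leq CQ(v)$ for $h$ in a fixed compact set. Hence $S(g)\leq CS(gh)$ for such $h$.

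By reduction theory, it is therefore enough to consider $g=g_{0,Y}$ with $Y\geq1/2$. For $0\leq x\leq1$ and $Y\leq y\leq2Y$, the element $g^{-1}g_{x,y}$ stays in a compact set. Thus
$$S(g)\leq C\int_Y^{2Y}\!\!\int_0^1S(g_{x,y})\,dx\,\frac{dy}y .$$
For each unit vector $v$, Parseval's identity, \eqref{e:whittaker} and \eqref{e:IHL} give
$$\int_Y^{2Y}\!\!\int_0^1|\iota(v)(g_{x,y})|^2dx\,\frac{dy}y=\int_\R|W_v(y)|^2\sum_{\frac{|y|}{2Y}\leq m\leq\frac{|y|}Y}\frac{|\lambda_\psi(m)|^2}m\,\frac{dy}{|y|}\leq C_\nu t^\nu .$$
We apply this to $v=e^{2in\theta}$ and use $\sum_n(1+n^2/N^2)^{-1}\leq CN$.
\end{proof}

In particular, $\sup|\psi^{(n)}|$ grows at most polynomially in $n$, so $\ell$ is continuous on $C^\infty(\T^3)$. Also, $|\la\Pi(h)w,w'\ra|\leq\|w\|_\infty\|w'\|_\infty\,\Xi(h)^3$, where $\Xi$ is the Harish-Chandra function, and $\Xi^3\in L^1(G)$. Hence \eqref{e:ichino} extends to all $w\in C^\infty(\T^3)$.

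\subsubsection{The test vector}
Put $c_j=1-2t_j/T$. Then $\sum c_j=1$, and the hypothesis of the theorem gives $\delta\leq|c_j|\leq1$. On triples of pairwise independent vectors of $\R^2$, define
$$\mathcal K=|\xi_2\wedge\xi_3|^{-\frac12+iTc_1}\,|\xi_3\wedge\xi_1|^{-\frac12+iTc_2}\,|\xi_1\wedge\xi_2|^{-\frac12+iTc_3}.$$
This function is homogeneous of degree $-1+2it_j$ in $\xi_j$, and is invariant under matrices of determinant $\pm1$. Its modulus does not depend on the $t_j$.

Fix a nonzero function $\rho\geq0$ in $C^\infty(\T^3)$, supported near one triple of distinct points, and let $w=\rho\,\mathcal K$. If $\det h<0$, then $h$ reverses the cyclic order on $\T$, so $\Pi(h)w$ and $w$ have disjoint supports. If $\det h>0$, then
$$\la\Pi(h)w,w\ra=\int_{\T^3}(\rho\circ h^{-1})\,\rho\,|\mathcal K|^2 .$$
This is nonnegative, positive near the identity, and independent of the forms. The integral over $G$ in \eqref{e:ichino} is therefore a fixed positive constant. By \eqref{e:IHL},
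\begin{equation}\label{e:Lperiod}
L\big(\tfrac12,\psi_1\times\psi_2\times\psi_3\big)\leq C_\nu T^\nu|\ell(w)|^2 .
\end{equation}

In angular coordinates $(x,y,z)$, we have $w=e^{iT\phi}a$, with the fixed amplitude $a=\rho|\mathcal K|$ and the phase
$$\phi=c_1\log|\sin(y-z)|+c_2\log|\sin(z-x)|+c_3\log|\sin(x-y)| .$$
Here $p=c_1/\sin^2(y-z)$, $q=c_2/\sin^2(z-x)$ and $r=c_3/\sin^2(x-y)$. The first term of \eqref{e:D}, divided by $pqr$, is
$$p\,\partial_x\log\Big|\frac qr\Big|=\frac{2c_1\big(\cot(x-y)-\cot(x-z)\big)}{\sin^2(y-z)}=\frac{-2c_1}{\sin(x-y)\sin(y-z)\sin(z-x)} .$$
The other two terms follow by cyclic permutation. As $\sum c_j=1$, we get
$$\cD=\frac{-2pqr}{\sin(x-y)\sin(y-z)\sin(z-x)} .$$
So $\phi$ is twisted on $\supp a$, with bounds that depend only on $\delta$.

\subsubsection{Conclusion}
Let $N=C_3T$, where $C_3$ is a large constant. Integration by parts gives $\hat w(n)=O(|n|^{-\infty})$ when $\max_j|n_j|>N$. By Lemma \ref{l:eval}, these terms contribute $O(1)$ to $\ell(w)$. The remaining terms give a constant multiple of
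$$\int_{\Gamma\backslash G}\Lambda(f_1^g,f_2^g,f_3^g)\,dg,\qquad f_j^g(\theta)=\sum_{|n|\leq N}\psi_j^{(n)}(g)e^{-2in\theta},$$
where $\Lambda$ has phase $\phi$, amplitude $a$ and large parameter $T$. Lemma \ref{l:eval} shows that $\|f_j^g\|_{L^2(\T)}\leq C_\nu T^{1/2+\nu}$, uniformly in $g$. Since $\Gamma\backslash G$ has finite volume, \eqref{e:23} yields
$$|\ell(w)|\leq C_{\delta,\nu}\,T^{-\frac23+\frac32+\nu}=C_{\delta,\nu}\,T^{\frac56+\nu}.$$
Together with \eqref{e:Lperiod}, this proves Theorem \ref{t:L}.\qed

\appendix

\section{Sharpness on the sphere}\label{a:sphere}

\begin{prop}
There is $c>0$ such that, for every large even $l$, some real spherical harmonic $\psi$ of degree $l$ on $S^2$, with $\|\psi\|_{L^2}=1$, satisfies $|\int\psi^3|\geq c\,l^{-1/6}$.
\end{prop}

\begin{proof}
By polarization, and by taking real and imaginary parts, it suffices to find nonzero complex harmonics of degree $l$ with $|\int\psi_1\psi_2\psi_3|\geq c\,l^{-1/6}\prod\|\psi_k\|_{L^2}$. We use three beams of width $\eps=\kappa\,l^{-1/3}$, where $\kappa$ is a small constant.

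Let $e_0$ be the north pole, let $e_1,e_2,e_3$ be horizontal unit vectors with sum zero, and let $n_k=e_0\times e_k$. The vectors $\zeta_k(s)=\cos s\,e_0+\sin s\,n_k+ie_k$ are isotropic. Hence
$$Q_{k,s}(x)=(x\cdot\zeta_k(s))^l,\qquad\psi_k=l^{1/2}\int_{-\eps}^\eps Q_{k,s}\,ds$$
are spherical harmonics of degree $l$. By Wick's formula for Gaussian integrals, $\la Q_{k,s},Q_{k,s'}\ra$ is proportional to $(\zeta_k(s)\cdot\overline{\zeta_k(s')})^l$. It thus equals $\|Q_{k,0}\|^2\cos^{2l}\frac{s-s'}2$. Moreover,
\begin{equation}\label{e:beam}
|Q_{k,s}(x)|^2=\big(1-(\cos s\;x\cdot n_k-\sin s\;x\cdot e_0)^2\big)^l,
\end{equation}
so $\|Q_{k,0}\|^2\leq Cl^{-1/2}$. It follows that $\|\psi_k\|^2\leq C\eps$.

By \eqref{e:beam}, $\psi_k=O(l^{-\infty})$ unless $|x\cdot n_k|\leq3\eps$. The product $\psi_1\psi_2\psi_3$ is therefore negligible outside two discs of radius $C\eps$ around $\pm e_0$. These discs contribute equally because $l$ is even.

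On the disc around $e_0$, write $x=\sin a_k\,e_k+\cos a_k(\cos b_k\,e_0+\sin b_k\,n_k)$, with $a_k,b_k=O(\eps)$. Then
$$Q_{k,s}(x)=e^{ila_k}\Big(1-e^{-ia_k}\cos a_k\big(1-\cos(s-b_k)\big)\Big)^l=e^{ila_k}e^{-\frac l2(s-b_k)^2(1+O(\eps))}.$$
Consequently
$$\psi_k=e^{ila_k}\big(A_k+O(\eps)\big),\qquad A_k=l^{1/2}\int_{-\eps}^\eps e^{-l(s-b_k)^2/2}\,ds .$$
We have $0\leq A_k\leq\sqrt{2\pi}$, and $A_k\geq1$ where $|b_k|\leq\eps/2$, provided $l$ is large. Since $\sum_k\sin a_k=0$, we also have $l\sum_ka_k=O(l\eps^3)=O(\kappa^3)$. Fix $\kappa$ so small that the cosine of this angle is at least $1/2$ on the disc. Then $\operatorname{Re}\int\psi_1\psi_2\psi_3\geq c\eps^2$ for large $l$. As $\prod\|\psi_k\|\leq C\eps^{3/2}$, the ratio is at least a constant times $\eps^{1/2}=\kappa^{1/2}l^{-1/6}$.
\end{proof}

\begin{thebibliography}{HMN22}

\bibitem[BR02]{BR02} J. Bernstein and A. Reznikov, \emph{Sobolev norms of automorphic functionals}, Int. Math. Res. Not. (2002), no. 40.

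\bibitem[BR10]{BR10} J. Bernstein and A. Reznikov, \emph{Subconvexity bounds for triple $L$-functions and representation theory}, Ann. of Math. 172 (2010).

\bibitem[Be77]{Be77} M. V. Berry, \emph{Regular and irregular semiclassical wavefunctions}, J. Phys. A 10 (1977).

\bibitem[BH08]{BH08} V. Blomer and G. Harcos, \emph{The spectral decomposition of shifted convolution sums}, Duke Math. J. 144 (2008).

\bibitem[BJN23]{BJN23} V. Blomer, S. Jana and P. D. Nelson, \emph{The Weyl bound for triple product $L$-functions}, Duke Math. J. 172 (2023).

\bibitem[BGT05]{BGT05} N. Burq, P. G\'erard and N. Tzvetkov, \emph{Bilinear eigenfunction estimates and the nonlinear Schr\"odinger equation on surfaces}, Invent. Math. 159 (2005).

\bibitem[Ch20]{Ch20} M. Christ, \emph{On trilinear oscillatory integral inequalities and related topics}, arXiv:2007.12753.

\bibitem[Han15]{Han15} X. Han, \emph{Small scale quantum ergodicity in negatively curved manifolds}, Nonlinearity 28 (2015).

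\bibitem[HeRa92]{HeRa92} D. Hejhal and B. Rackner, \emph{On the topography of Maass waveforms for $PSL(2,\Z)$}, Experiment. Math. 1 (1992).

\bibitem[HR16]{HR16} H. Hezari and G. Rivi\`ere, \emph{$L^p$ norms, nodal sets, and quantum ergodicity}, Adv. Math. 290 (2016).

\bibitem[HL94]{HL94} J. Hoffstein and P. Lockhart, \emph{Coefficients of Maass forms and the Siegel zero}, Ann. of Math. 140 (1994).

\bibitem[H\"o73]{Ho73} L. H\"ormander, \emph{Oscillatory integrals and multipliers on $FL^p$}, Ark. Mat. 11 (1973).

\bibitem[HMN22]{HMN22} Y. Hu, P. Michel and P. D. Nelson, \emph{The subconvexity bound for triple product and Rankin--Selberg $L$-functions}, preprint, 2022.

\bibitem[Hu24]{Hu24} B. Huang, \emph{The cubic moment of Hecke--Maass cusp forms and moments of $L$-functions}, Math. Ann. 389 (2024).

\bibitem[Hum18]{Hum18} P. Humphries, \emph{Equidistribution in shrinking sets and $L^4$-norm bounds for automorphic forms}, Math. Ann. 371 (2018).

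\bibitem[Ic08]{Ic08} A. Ichino, \emph{Trilinear forms and the central values of triple product $L$-functions}, Duke Math. J. 145 (2008).

\bibitem[Iw92]{Iw92} H. Iwaniec, \emph{The spectral growth of automorphic $L$-functions}, J. Reine Angew. Math. 428 (1992).

\bibitem[JN02]{JN02} D. Jakobson and N. Nadirashvili, \emph{Quasi-symmetry of $L^p$ norms of eigenfunctions}, Comm. Anal. Geom. 10 (2002).

\bibitem[Li13]{Li13} X. Li, \emph{Bilinear Hilbert transforms along curves, I: The monomial case}, Anal. PDE 6 (2013).

\bibitem[MV10]{MV10} P. Michel and A. Venkatesh, \emph{The subconvexity problem for $GL_2$}, Publ. Math. IH\'ES 111 (2010).

\bibitem[MS08]{MS08} S. D. Miller and W. Schmid, \emph{The Rankin--Selberg method for automorphic distributions}, in Representation Theory and Automorphic Forms, Progr. Math. 255, Birkh\"auser, 2008.

\bibitem[Ne23]{Ne23} P. D. Nelson, \emph{Spectral aspect subconvex bounds for $U_{n+1}\times U_n$}, Invent. Math. 232 (2023).

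\bibitem[So93]{So93} C. D. Sogge, \emph{Fourier Integrals in Classical Analysis}, Cambridge University Press, 1993.

\bibitem[So16]{So16} C. D. Sogge, \emph{Localized $L^p$-estimates of eigenfunctions: a note on an article of Hezari and Rivi\`ere}, Adv. Math. 289 (2016).

\bibitem[Wa02]{Wa02} T. Watson, \emph{Rankin triple products and quantum chaos}, thesis, Princeton University, 2002.

\bibitem[Wy22]{Wy22} E. L. Wyman, \emph{Triangles and triple products of Laplace eigenfunctions}, J. Funct. Anal. 282 (2022).

\bibitem[WXZ26]{WXZ26} E. L. Wyman, Y. Xi and Y. Zhang, \emph{Polygons and multi-product of eigenfunctions}, arXiv:2602.04664.

\bibitem[Xi17]{Xi17} L. Xiao, \emph{Sharp estimates for trilinear oscillatory integrals and an algorithm of two-dimensional resolution of singularities}, Rev. Mat. Iberoam. 33 (2017).

\end{thebibliography}

\end{document}
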